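\documentclass{article}

\usepackage{times}
\usepackage{amssymb,amsmath,amsthm}

\def\rr{\mathbb R}
\def\G{\mathcal G}
\def\F{\mathcal F}
\def\d{\mathrm{d}}
\def\e{\mathrm{e}}
\def\half{{\textstyle\frac12}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{{\Large\textbf{Symmetrized time delay and the parallel postulate\\ for Riemannian planes}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a complete Riemannian plane satisfying Euclid's parallel postulate is flat. No
condition is imposed on the curvature or on the geometry at infinity. This answers a question
of Burns and Knieper. The proof compares the number of crossings between the geodesics that meet
a disc with their symmetrized time delay. It gives a sharp upper bound for the area of discs in
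terms of the probability that two geodesics cross. We also show that the Euclidean plane is the
only complete noncompact surface on which almost all pairs of geodesics meet exactly once.
\end{abstract}

\section{Introduction}\label{intro}

The subject of this paper is the parallel postulate in Riemannian geometry. A \emph{Riemannian
plane} is a smooth complete Riemannian surface diffeomorphic to $\rr^2$. Geodesics have unit
speed and are defined on all of $\rr$. We take the postulate in Playfair's form, where
geodesics differing only by their parametrization are identified:
\begin{enumerate}
\item[(P)] Given a geodesic $\gamma$ and a point $x$ not on $\gamma$, exactly one geodesic
through $x$ is disjoint from $\gamma$.
\end{enumerate}
We establish four results:
\begin{enumerate}
\item[(A)] A Riemannian plane satisfying (P) is isometric to the Euclidean plane.
\item[(B)] So is every complete connected noncompact surface on which almost all pairs of
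geodesics have exactly one common point.
\item[(C)] In a Riemannian plane without conjugate points, suppose that for each
$\rho\ge\rho_0$ two random geodesics meeting the disc $B(o,\rho)$ cross with probability at
least $p>0$. Then the area of $B(o,\rho_0)$ is at most $\pi\rho_0^2/p$, and this bound is sharp.
\item[(D)] A Riemannian plane without conjugate points is flat if its symmetrized time delay
vanishes identically.
\end{enumerate}

The question answered by (A) goes back to Burns and Knieper \cite{BK} (see also \cite{BM,GGS}).
It belongs to the circle of rigidity problems that began with Hopf's theorem on tori without
conjugate points \cite{Hopf,BI}. Planes without conjugate points are known to be flat under
various conditions at infinity: if they are Euclidean outside a compact set \cite{GrG}, if they
are asymptotically Euclidean to a sufficiently high order \cite{GMT}, or if their area growth is
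exactly Euclidean \cite{BE}. The postulate is a qualitative statement and gives no evident
control of this kind. To our knowledge the best earlier result on it is that of Ge, Guijarro and
Sol\'orzano \cite{GGS}, who obtain flatness for planes admitting a total curvature. Statement (B)
is the noncompact counterpart of Croke's characterization of the hemisphere \cite{Croke}.

One quantity in the proof is named after an analogue in scattering theory. G\'erard and Tiedra de Aldecoa \cite{GT}
compare the sojourn time of a particle in dilated regions with the \emph{mean} of an incoming and
an outgoing free sojourn time. They show that this symmetrized time delay, which originates in
multichannel scattering, has a limit in situations where the usual time delay has none. A general
Riemannian plane has no free dynamics, but the same prescription makes sense. Fix a point $o$ and
let $r:=d(o,\cdot\,)$. A Euclidean line with impact parameter $\lambda$ spends the time
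$$
T^0_\lambda(s):=2\sqrt{s^2-\lambda^2}
$$
in the disc of radius $s\ge\lambda$. For the piece $\gamma|_{[-t,t]}$ of a geodesic, one can
evaluate this free sojourn time either at the incoming radius or at the outgoing radius. We use
the mean of the two:
\begin{equation}\label{delay}
\tau^\lambda_t(\gamma,o):=2t-\half\big[T^0_\lambda\big(r(\gamma(-t))\big)
+T^0_\lambda\big(r(\gamma(t))\big)\big].
\end{equation}
Neither one-sided difference has a sign. In the absence of conjugate points, however,
\eqref{delay} has a nonpositive limit as $t\to+\infty$. This is the familiar inequality for the
sum of the two Busemann functions of a line \cite{CG}.

We integrate this inequality over the geodesics meeting a disc. The result bounds the integral
over the plane of a function of the angle under which the disc is seen. (Averages of derivatives
of distance functions over the unit tangent bundle also play a central role in \cite{BI}.) By a
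classical formula of Crofton \cite{Crofton}, the measure of the crossing pairs among the same
geodesics is another integral of this type. Such a count of pairs is also used in \cite{Croke}.
The new observation is that both integrands vanish to third order at small angles, so that the
time delay controls the crossings, however far away they occur. This forces quadratic area
growth. A comparison between a well-chosen disc and its dilations then gives the sharp constant.

Section \ref{angles} collects some elementary estimates. In Section \ref{geodesics} we study the
symmetrized time delay and derive the two integral relations just described. Statement (C) is
Theorem \ref{area} in Section \ref{discs}, and statements (A), (B), (D) are contained in Theorem
\ref{main} in Section \ref{postulate}. The role of the hypotheses is discussed in Remarks
\ref{minimizing} and \ref{finsler}. The appendix contains the topological arguments which exclude
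conjugate points.

\section{Averaged angle functions}\label{angles}

For $\omega\in[0,\frac\pi2]$ and $\theta\in[0,\frac\pi2)$ we set
$$
q(\omega):=2\omega-\sin2\omega,\qquad k(\theta):=\tan\theta-\theta,
$$
and
\begin{equation}\label{defD}
D(\theta,\omega):=\int_\theta^\omega\d u\,\Big(1-\frac{\cos u}{\cos\theta}\Big)
=\omega-\frac{\sin\omega}{\cos\theta}+k(\theta).
\end{equation}
The functions $q$ and $k$ are increasing and vanish to third order at $0$, since
$q'(\omega)=4\sin^2\omega$ and $k'(\theta)=\tan^2\theta$.

\begin{lemma}\label{elementary}
Let $\omega\in[0,\frac\pi2]$ and $\theta\in[0,\frac\pi2)$. Then:
\begin{enumerate}
\item[(a)] $D(\theta,\omega)\ge0$, and $q(\omega-\theta)\le8D(\theta,\omega)$ if $\omega\ge\theta$.
\item[(b)] $q(\omega)^{1/3}\le q(\theta)^{1/3}+2D(\theta,\omega)^{1/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The integrand in \eqref{defD} has the sign of $u-\theta$, so $D\ge0$. For
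$\theta\le u\le\frac\pi2$ one has $\cos u\le\cos\theta\cos(u-\theta)$. Together with
$q'(u)=4(1-\cos u)(1+\cos u)\le8(1-\cos u)$, this gives for $\omega\ge\theta$
$$
8D(\theta,\omega)\ge8\int_0^{\omega-\theta}\d u\,(1-\cos u)\ge q(\omega-\theta).
$$
Point (b) is clear if $\omega\le\theta$. Next, the function
$$
\frac{q(\omega)}{\omega^3}=4\int_0^1\d u\,\Big(\frac{\sin u\omega}\omega\Big)^2
$$
is decreasing on $(0,\frac\pi2]$, so $q^{1/3}$ is subadditive on $[0,\frac\pi2]$. For
$\omega\ge\theta$ we therefore have $q(\omega)^{1/3}\le q(\theta)^{1/3}+q(\omega-\theta)^{1/3}$,
and we apply (a).
\end{proof}

We also need averages of $q$ and $k$ over dilations. For $g\in\{q,k\}$, $\lambda\in(0,1]$ and
$\varepsilon\in[0,\half]$, let
$$
I_\varepsilon(g,\lambda):=\int_1^\infty\d(s^{2+\varepsilon})\,
g\big(\arcsin{\textstyle\frac\lambda s}\big).
$$

\begin{lemma}\label{averages}
\begin{enumerate}
\item[(a)] $I_\varepsilon(g,\lambda)$ is finite, and it tends to $I_0(g,\lambda)$ as
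$\varepsilon\searrow0$.
\item[(b)] One has $I_0(q,1)=\pi$, and
$$
I_0(k,\cos\eta)={\textstyle\frac\pi2}-\eta-\sin\eta\cos\eta,\qquad\eta\in[0,{\textstyle\frac\pi2}).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
The function $s\mapsto g(\arcsin\frac\lambda s)$ is $O(s^{-3})$ at infinity and
$O((s-1)^{-1/2})$ near $s=1$, so (a) holds by dominated convergence. Writing $g$ as the integral
of $g'$ and exchanging the integrals, we find
$$
I_0(g,\lambda)=\int_0^{\arcsin\lambda}\d u\,g'(u)\Big(\frac{\lambda^2}{\sin^2u}-1\Big).
$$
For $g=q$ and $\lambda=1$ the integrand is $4\cos^2u$. For $g=k$ and $\lambda=\cos\eta$ it is
$1-\sin^2\eta/\cos^2u$, and the upper limit is $\frac\pi2-\eta$. This proves (b).
\end{proof}

\section{Symmetrized time delay of geodesics}\label{geodesics}

\subsection{Sojourn times}\label{sojourn}

Throughout Sections \ref{geodesics} and \ref{discs} we work under the following hypothesis.

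\begin{assumption}\label{ncp}
$M$ is a Riemannian plane without conjugate points.
\end{assumption}

By the Cartan--Hadamard theorem, each exponential map $\exp_x$ is then a diffeomorphism. Hence
$d(\gamma(s),\gamma(t))=|s-t|$ for every geodesic $\gamma$, and two different geodesics meet at
most once. We fix $o\in M$. The function $r=d(o,\cdot\,)$ is smooth on $M\setminus\{o\}$, with
$|\nabla r|=1$. We write $B_\rho:=\{r<\rho\}$, and $V(\rho)$ for the area of $B_\rho$. The area
element is denoted by $\d A$ and the unit tangent bundle by $SM$.

For $0\le\lambda\le\rho$, $\rho>0$, and $r(x)>\rho$, let
$$
\theta_\lambda(x):=\arcsin\frac\lambda{r(x)}.
$$
We define a function $F_\lambda$ on $SM$ as follows. For $v\in S_xM$,
$$
F_\lambda(v):=
\begin{cases}
1&\text{if }r(x)\le\rho,\\[2pt]
1-\dfrac{|\d r(v)|}{\cos\theta_\lambda(x)}&\text{if }r(x)>\rho.
\end{cases}
$$
The Busemann functions of a geodesic $\gamma$ are
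$$
b_\pm(x):=\lim_{t\to+\infty}\big[d(x,\gamma(\pm t))-t\big].
$$
These limits exist because the bracket is nonincreasing in $t$ and bounded below, and they are
$1$-Lipschitz in $x$.

\begin{lemma}\label{sign}
Let $\gamma$ be a geodesic.
\begin{enumerate}
\item[(a)] For each $\lambda\ge0$ one has
$$
\tau(\gamma,o):=\lim_{t\to+\infty}\tau^\lambda_t(\gamma,o)=-b_+(o)-b_-(o)\le0.
$$
\item[(b)] If $\gamma(0)\in B_\rho$ and $0\le\lambda\le\rho$, then
$$
\limsup_{t\to+\infty}\int_{-t}^t\d u\,F_\lambda(\dot\gamma(u))
\le2\sqrt{\rho^2-\lambda^2}+\tau(\gamma,o)\le2\sqrt{\rho^2-\lambda^2}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Set $r_\pm:=r(\gamma(\pm t))$. Then $r_\pm\to\infty$, and so
$\half T^0_\lambda(r_\pm)-r_\pm\to0$. This gives the value of the limit in (a). Its sign follows
from $2t=d(\gamma(-t),\gamma(t))\le r_-+r_+$.

For (b), take $t$ so large that $r_\pm>\rho$. On the set $\{r>\rho\}$ we have
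$$
1-F_\lambda(\dot\gamma(u))=\Big|\frac\d{\d u}\sqrt{r(\gamma(u))^2-\lambda^2}\Big|,
$$
and elsewhere $1-F_\lambda=0$. Let $t_0$ be the last time in $[0,t]$ at which
$r(\gamma(t_0))=\rho$. Integrating over $(t_0,t]$, we obtain
$$
\int_0^t\d u\,\big[1-F_\lambda(\dot\gamma(u))\big]\ge\half T^0_\lambda(r_+)-\sqrt{\rho^2-\lambda^2}.
$$
The same inequality holds on $[-t,0]$, with $r_-$ in place of $r_+$. Adding the two gives
$$
\int_{-t}^t\d u\,F_\lambda(\dot\gamma(u))\le\tau^\lambda_t(\gamma,o)+2\sqrt{\rho^2-\lambda^2},
$$
and we let $t\to+\infty$.
\end{proof}

We call $\tau(\gamma,o)$ the \emph{symmetrized time delay} of $\gamma$ with respect to $o$. A
shift of the time origin changes $b_+$ and $b_-$ by opposite constants, and time reversal
exchanges them. So $\tau(\gamma,o)$ does not depend on the parametrization of $\gamma$.

\subsection{Visual angles}\label{visual}

Let $\G$ be the space of oriented geodesics, \emph{i.e.} the quotient of $SM$ by the geodesic
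flow. The flow acts freely and properly, and it preserves the Liouville measure $\d A\,\d\phi$,
where $\d\phi$ is the angle measure on the fibres. Thus $\G$ carries a measure $\mu$ such that
\begin{equation}\label{santalo}
\int_\G\d\mu(\gamma)\int_\rr\d t\,F(\dot\gamma(t))=\int_M\d A(x)\int_{S_xM}\d\phi\,F
\end{equation}
for every Borel function $F\ge0$ on $SM$. The geodesics crossing a given geodesic $\gamma$ are
parametrized by the crossing point $\gamma(t)$ and the crossing angle $\phi$, and in these
coordinates
\begin{equation}\label{transversal}
\d\mu=|\sin\phi|\,\d t\,\d\phi.
\end{equation}
Both formulas are standard (see \cite[Chap.~19]{Santalo}).

Let $\G_\rho\subset\G$ be the open set of geodesics meeting $B_\rho$. Its measure is positive. It
is finite by \eqref{santalo}, because each of its elements spends a time at least $1$ in
$B_{\rho+1}$. We set
$$
L(\rho):=\half\mu(\G_\rho),\qquad
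\Pi(\rho):=\frac{(\mu\otimes\mu)\{(\gamma,\gamma')\in\G_\rho^2\mid\gamma\text{ and }\gamma'
\text{ cross}\}}{\mu(\G_\rho)^2}.
$$
So $\Pi(\rho)$ is the probability that two independent random geodesics meeting $B_\rho$ cross
somewhere in $M$. In the Euclidean plane $L(\rho)=2\pi\rho$ and $\Pi(\rho)=1$.

For $x\in M$, let $E_x\subset S_xM$ be the set of vectors tangent to elements of $\G_\rho$, and
let $\omega(x)\in[0,\frac\pi2]$ be one quarter of its length. If $x\in B_\rho$, then $E_x=S_xM$
and $\omega(x)=\frac\pi2$. If $x\notin B_\rho$, the directions from $x$ to the points of the
connected set $B_\rho$ form a connected set $J\subset S_xM$, and $E_x=J\cup(-J)$. In both cases
$E_x$ consists, up to finitely many points, of two opposite arcs of length $2\omega(x)$. Note
that we do not assume $B_\rho$ to be convex.

The next lemma is Crofton's formula \cite{Crofton}, written for the surface $M$.

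\begin{lemma}\label{crofton}
For each $\rho>0$ one has
$$
\int_M\d A\,q(\omega)=\half\Pi(\rho)L(\rho)^2.
$$
\end{lemma}

\begin{proof}
Two different geodesics cross at most once. Applying first \eqref{transversal} and then
\eqref{santalo}, we see that the measure of the crossing pairs in $\G_\rho^2$ is
$$
4\Pi(\rho)L(\rho)^2=\int_M\d A(x)\int_{E_x}\d\phi\int_{E_x}\d\phi'\,|\sin(\phi-\phi')|.
$$
The inner double integral equals
$$
4\int_0^{2\omega}\d\phi\int_0^{2\omega}\d\phi'\,|\sin(\phi-\phi')|
=8\int_0^{2\omega}\d u\,(2\omega-u)\sin u=8q(\omega).\qedhere
$$
\end{proof}

The sign of the time delay gives a second relation for the same function $\omega$.

\begin{proposition}\label{integrated}
For each $\rho>0$ and $0\le\lambda\le\rho$ one has
\begin{equation}\label{key}
\frac\pi2V(\rho)+\int_{\{r>\rho\}}\d A\,D(\theta_\lambda,\omega)
\le\sqrt{\rho^2-\lambda^2}\,L(\rho)+\int_{\{r>\rho\}}\d A\,k(\theta_\lambda).
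\end{equation}
\end{proposition}

\begin{proof}
We may suppose that the last integral is finite. Let $r(x)>\rho$, and measure the angle $\phi$ on
$S_xM$ from $\nabla r$, so that $\d r(v)=\cos\phi$. The integral over $S_xM$ of the negative part
of $F_\lambda$ is
$$
4\int_0^{\theta_\lambda}\d\phi\,\Big(\frac{\cos\phi}{\cos\theta_\lambda}-1\Big)=4k(\theta_\lambda).
$$
Hence this negative part is integrable over $SM$, and by \eqref{santalo} it is integrable along
almost every geodesic. For such a geodesic in $\G_\rho$, Lemma \ref{sign}.(b) gives
$\int_\rr\d t\,F_\lambda(\dot\gamma(t))\le2\sqrt{\rho^2-\lambda^2}$. We integrate over $\G_\rho$
and apply \eqref{santalo} to the positive and negative parts separately. This yields
\begin{equation}\label{intF}
\int_M\d A(x)\int_{E_x}\d\phi\,F_\lambda\le4\sqrt{\rho^2-\lambda^2}\,L(\rho).
\end{equation}
The inner integral is $2\pi$ for $x\in B_\rho$. Among the subsets of the circle of length
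$4\omega$, the integral of $|\cos\phi|$ is largest for the two arcs of length $2\omega$ centred at
$0$ and $\pi$, where it equals $4\sin\omega$. For $r(x)>\rho$ we thus get from \eqref{defD}
$$
\int_{E_x}\d\phi\,F_\lambda\ge4\Big(\omega-\frac{\sin\omega}{\cos\theta_\lambda}\Big)
=4D(\theta_\lambda,\omega)-4k(\theta_\lambda).
$$
Since the circle $\{r=\rho\}$ has zero area, \eqref{key} now follows from \eqref{intF}.
\end{proof}

\section{Rigidity}\label{rigidity}

\subsection{Area of discs}\label{discs}

We begin with a rough bound, obtained from the case $\lambda=0$ of \eqref{key}.

\begin{lemma}\label{rough}
For each $\rho>0$ one has $\Pi(\rho)V(\rho)\le\frac{32}\pi\rho^2$.
\end{lemma}

\begin{proof}
For $\lambda=0$, inequality \eqref{key} reads
\begin{equation}\label{key0}
\frac\pi2V(\rho)+\int_{\{r>\rho\}}\d A\,D(0,\omega)\le\rho L(\rho).
\end{equation}
On $B_\rho$ we have $q(\omega)=\pi\le8\cdot\frac\pi2$, and on $\{r>\rho\}$ we have
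$q(\omega)\le8D(0,\omega)$ by Lemma \ref{elementary}.(a). So Lemma \ref{crofton} and \eqref{key0}
give $\half\Pi(\rho)L(\rho)^2\le8\rho L(\rho)$, that is, $\Pi(\rho)L(\rho)\le16\rho$. Finally,
\eqref{key0} also shows that $V(\rho)\le\frac2\pi\rho L(\rho)$.
\end{proof}

The sharp bound uses values of $\lambda$ close to $\rho$.

\begin{theorem}\label{area}
Suppose that Assumption \ref{ncp} holds. Then for every $o\in M$ and $\rho_0>0$,
\begin{equation}\label{sharp}
V(\rho_0)\,\inf_{\rho\ge\rho_0}\Pi(\rho)\le\pi\rho_0^2.
\end{equation}
\end{theorem}

\begin{proof}
Let $p$ be the infimum in \eqref{sharp}. We may suppose that $p>0$. Fix $\eta\in(0,\frac\pi2)$
and $\varepsilon\in(0,\half]$.

(i) We first choose a radius, in the manner of a P\'olya peak. By Lemma \ref{rough},
$V(s)/s^2$ is bounded on $[\rho_0,\infty)$. Therefore the continuous function
$V(s)/s^{2+\varepsilon}$ attains its maximum over $[\rho_0,\infty)$ at some point $\rho$. We have
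$$
a:=\frac{V(\rho)}{\rho^2}\ge\frac{V(\rho_0)}{\rho_0^2},\qquad\Pi(\rho)\ge p.
$$
After rescaling the metric, which changes neither $a$ nor the crossing probability, we can assume
that $\rho=1$. Then
$$
V(s)-V(1)\le a(s^{2+\varepsilon}-1),\qquad s\ge1.
$$
For $g\in\{q,k\}$ and $\lambda\in(0,1]$, the function $g(\theta_\lambda)$ is a nonnegative
decreasing function of $r$ on $\{r>1\}$. Its superlevel sets are annuli $\{1<r<s\}$. Integrating
the last inequality over the levels, we get
\begin{equation}\label{dilation}
\int_{\{r>1\}}\d A\,g(\theta_\lambda)\le a\,I_\varepsilon(g,\lambda).
\end{equation}

(ii) We now bound the number of crossings from above. Inequality \eqref{key} with
$\lambda=\rho=1$, combined with \eqref{dilation}, gives
$$
\int_{\{r>1\}}\d A\,D(\theta_1,\omega)\le a\big[I_\varepsilon(k,1)-{\textstyle\frac\pi2}\big].
$$
We use Lemma \ref{elementary}.(b) with $\theta=\theta_1$ on $\{r>1\}$, and the equality
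$q(\omega)=\pi$ on $B_1$. By Minkowski's inequality in $L^3(M)$,
$$
\Big(\int_M\d A\,q(\omega)\Big)^{1/3}
\le\Big(\pi a+\int_{\{r>1\}}\d A\,q(\theta_1)\Big)^{1/3}
+2\Big(\int_{\{r>1\}}\d A\,D(\theta_1,\omega)\Big)^{1/3}.
$$
With Lemma \ref{crofton} and \eqref{dilation}, this implies
\begin{equation}\label{upper}
\half p\,L(1)^2\le a\,C_\varepsilon,
\end{equation}
where
$$
C_\varepsilon:=\Big\{\big[\pi+I_\varepsilon(q,1)\big]^{1/3}
+2\big[I_\varepsilon(k,1)-{\textstyle\frac\pi2}\big]^{1/3}\Big\}^3.
$$

(iii) Next we bound the number of geodesics from below. We take $\lambda=\cos\eta$ in \eqref{key},
drop the nonnegative integral of $D$, and use \eqref{dilation}. The result is
\begin{equation}\label{lower}
L(1)\ge a\,c_{\varepsilon,\eta},\qquad
c_{\varepsilon,\eta}:=\frac{\frac\pi2-I_\varepsilon(k,\cos\eta)}{\sin\eta}.
\end{equation}

(iv) The constants $C_\varepsilon$ and $c_{\varepsilon,\eta}$ do not depend on the radius chosen
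in (i). By Lemma \ref{averages},
$$
\lim_{\varepsilon\searrow0}C_\varepsilon=2\pi,\qquad
\lim_{\varepsilon\searrow0}c_{\varepsilon,\eta}=\frac\eta{\sin\eta}+\cos\eta.
$$
In particular $c_{\varepsilon,\eta}>0$ for small $\varepsilon$, and then \eqref{upper} and
\eqref{lower} give
$$
p\,\frac{V(\rho_0)}{\rho_0^2}\le p\,a\le\frac{2C_\varepsilon}{c_{\varepsilon,\eta}^2}.
$$
As $\varepsilon\searrow0$ and then $\eta\searrow0$, the right-hand side tends to $\pi$.
\end{proof}

\begin{remark}\label{cones}
Equality holds in \eqref{sharp} for the Euclidean plane, and the bound is asymptotically sharp
for every value of the crossing probability in $(0,1)$. Indeed, consider a rotationally symmetric
plane $\d r^2+f(r)^2\d\sigma^2$ with $f$ convex and $f(r)=\kappa(r-r_0)$ for large $r$, where
$\kappa>1$. Its curvature is nonpositive, and $V(\rho)\sim\kappa\pi\rho^2$. Clairaut's relation
gives $L(\rho)=2\pi f(\rho)$ and $\sin\omega=f(\rho)/f(r)$ for $r>\rho$. Lemmas
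\ref{averages}.(b) and \ref{crofton} then show that $\Pi(\rho)\to1/\kappa$ as $\rho\to\infty$.
\end{remark}

\subsection{The parallel postulate}\label{postulate}

From now on Assumption \ref{ncp} is no longer in force. On an arbitrary complete surface $M$, the
expression ``almost all pairs of geodesics'' refers to the product of the Liouville measures on
$SM\times SM$. Under Assumption \ref{ncp} this is equivalent to using $\mu\otimes\mu$, by
\eqref{santalo}. The following reduction is proved in the appendix.

\begin{proposition}\label{reduction}
Assumption \ref{ncp} holds in each of the following two cases:
\begin{enumerate}
\item[(a)] $M$ is a Riemannian plane satisfying {\rm(P)}.
\item[(b)] $M$ is a complete connected noncompact surface on which almost all pairs of geodesics
have exactly one common point.
\end{enumerate}
\end{proposition}

We can now state and prove the main theorem.

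\begin{theorem}\label{main}
For a smooth complete connected noncompact Riemannian surface $M$, the following conditions are
equivalent:
\begin{enumerate}
\item[(a)] $M$ is isometric to the Euclidean plane.
\item[(b)] $M$ is a Riemannian plane satisfying the parallel postulate {\rm(P)}.
\item[(c)] Almost all pairs of geodesics of $M$ have exactly one common point.
\item[(d)] $M$ satisfies Assumption \ref{ncp}, and $\tau(\gamma,o)=0$ for all geodesics $\gamma$
and all $o\in M$.
\item[(e)] $M$ satisfies Assumption \ref{ncp}, and $\lim_{\rho\to\infty}\Pi(\rho)=1$ for some
centre $o\in M$.
\end{enumerate}
\end{theorem}

\begin{proof}
Condition (a) clearly implies all the others.

(b)$\Rightarrow$(c). Assumption \ref{ncp} holds by Proposition \ref{reduction}.(a), so two
different geodesics meet at most once. Fix a geodesic $\gamma$. By (P), each fibre of $SM$
contains only two vectors tangent to a geodesic that is disjoint from $\gamma$ or equal to it.
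These vectors form a null set, and (c) follows from Fubini's theorem.

(c)$\Rightarrow$(a). Assumption \ref{ncp} holds by Proposition \ref{reduction}.(b), and
$\Pi(\rho)=1$ for every centre and every radius. Theorem \ref{area} then shows that
$V(\rho)\le\pi\rho^2$ for all $o$ and $\rho$. If $K$ denotes the Gauss curvature, then
$$
V(\rho)=\pi\rho^2-\frac\pi{12}K(o)\rho^4+o(\rho^4)\qquad\text{as }\rho\searrow0.
$$
Hence $K\ge0$ everywhere. Every geodesic $\gamma$ is minimizing, so its index form is nonnegative.
Applied to the test function $\max(1-|t|/T,0)$, this gives
$$
\int_{-T}^T\d t\,K(\gamma(t))\Big(1-\frac{|t|}T\Big)^2\le\frac2T.
$$
Letting $T\to+\infty$, we find that $K$ vanishes along $\gamma$. Thus $M$ is complete, flat and
simply connected, which proves (a).

(d)$\Rightarrow$(b). Let $\gamma$ be a geodesic and $x$ a point not on $\gamma$. Let
$v(t)\in S_xM$ be the direction of the segment from $x$ to $\gamma(t)$. The map $v$ is continuous.
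Moreover $v(t)\ne\pm v(t')$ for $t\ne t'$, because a geodesic through $x$ meets $\gamma$ at most
once. So $v(\rr)$ is an open arc of length at most $\pi$, with endpoints
$v_\pm:=\lim_{t\to\pm\infty}v(t)$. Set $x_\pm:=\exp_x(v_\pm)$. Passing to the limit in
$d(\exp_xv(t),\gamma(t))=d(x,\gamma(t))-1$, we get $b_\pm(x_\pm)=b_\pm(x)-1$. By (d) and Lemma
\ref{sign}.(a), $b_-=-b_+$ on $M$. Therefore
$$
d(x_-,x_+)\ge b_+(x_-)-b_+(x_+)=2.
$$
The broken geodesic from $x_-$ to $x_+$ through $x$ is thus minimizing, and so $v_-=-v_+$. It
follows that $v(\rr)$ is an open half-circle. The geodesic tangent to $v_\pm$ is then the only
one through $x$ which misses $\gamma$.

(e)$\Rightarrow$(a). Theorem \ref{area} gives $\limsup_{\rho\to\infty}V(\rho)/(\pi\rho^2)\le1$.
Bangert and Emmerich \cite[Thm.~1]{BE} proved that every Riemannian plane without conjugate points
satisfies $\liminf_{\rho\to\infty}V(\rho)/(\pi\rho^2)\ge1$, with equality only if it is flat.
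Hence (a) holds.
\end{proof}

The theorem of \cite{BE} enters only in the last implication. The proofs of statements (A)--(D)
do not depend on it.

\begin{remark}\label{minimizing}
It is essential that (P) be required for all geodesics $\gamma$, and not only for the globally
minimizing ones. Consider the complete nonflat metric $\d s^2+\e^{-2s^2}\d y^2$ on $\rr^2$. The
curves $\{y=\mathrm{const}\}$ are minimizing geodesics. On any other geodesic the Clairaut
constant $c=\e^{-2s^2}\dot y$ is nonzero, so $s$ stays bounded and $|c|\le|\dot y|\le1/|c|$. Such
a geodesic crosses all the curves $\{y=\mathrm{const}\}$. It is not minimizing, because a detour
through large values of $s$ joins two of its points with length $o(|y_1-y_2|)$. So the conclusion
of (P) holds in this plane for every minimizing geodesic $\gamma$.
\end{remark}

\begin{remark}\label{finsler}
Statement (A) fails for Finsler metrics. Every smooth strictly convex normed plane satisfies (P),
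and so do the complete metrics on $\rr^2$ whose geodesics are the affine lines (see
\cite{Busemann}). The Riemannian character of the metric is used in Section \ref{visual}, where a
single angle $\phi$ describes the Liouville measure, the density of crossings and the derivative
of the distance function.
\end{remark}

\section*{Appendix}

We use repeatedly two facts. Two different geodesics are transversal at each common point, and a
transversal crossing persists under small perturbations of the geodesics.

\begin{proof}[Proof of Proposition \ref{reduction}]
In both cases we shall show that $M$ is a plane, that every geodesic is injective, and that two
different geodesics have at most one common point. A minimizing segment between two points of a
geodesic is then the arc of that geodesic between them. So all geodesics are minimizing, and
there are no conjugate points.

(i) Suppose that we are in case (a). Fix a geodesic $\gamma$, and let $\F$ be the family
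consisting of $\gamma$ and of the geodesics disjoint from $\gamma$. By (P), each point of $M$ lies
on exactly one member of $\F$.

Let $\sigma\in\F$ and $x\in\sigma$. Since $\sigma$ has zero area, there are points $x_j\to x$ not
on $\sigma$. We may assume that unit vectors $v_j$ tangent at $x_j$ to the members of $\F$ converge
to some $v\in S_xM$. If a branch of $\sigma$ at $x$ were transversal to $v$, the geodesic tangent
to $v_j$ would cross $\sigma$ for large $j$, which is impossible. Hence $\sigma$ has a single
tangent line at $x$. Thus no two members of $\F$, equal or not, cross transversally. Applying the
same limiting argument to an arbitrary sequence $x_j\to x$, we see that the tangent lines of $\F$
form a continuous line field. As $M$ is simply connected, this line field is spanned by a
continuous unit vector field $Z$. We orient $Z$ so that $\dot\gamma=Z$ along $\gamma$. In
particular, $\gamma$ is either injective or a simple closed curve.

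(ii) Identify $M$ with $\rr^2$ and use Euclidean angles in this step. Let $c$ be a piecewise
smooth Jordan curve without cusps. The field $Z$ has no zeros, so its winding number along $c$ is
zero. By the theorem of turning tangents, the angle from $Z$ to the tangent of $c$ changes by
$\pm2\pi$ in one circuit, where the jumps at the corners are taken in $(-\pi,\pi)$. This shows
that $\gamma$ is not closed. Since $\gamma$ was arbitrary, all geodesics are injective.

Now suppose that another geodesic $\sigma$ meets $\gamma$ in two points. Then $\sigma\notin\F$, so
$\sigma$ is nowhere tangent to $Z$. The compact arcs of $\sigma$ and $\gamma$ between the two
points have finitely many intersections. Two of these that are consecutive on $\sigma$ determine a
Jordan curve made of one arc of $\gamma$ and one arc of $\sigma$. We run through this curve
starting with the arc of $\gamma$, in the direction of $Z$. The angle is $0$ on that arc. After
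the first corner it lies in $(-\pi,\pi)\setminus\{0\}$, and it stays in this set along $\sigma$.
After the second corner it therefore lies in $(-2\pi,2\pi)$. This is a contradiction, and case (a)
is settled.

(iii) Suppose now that we are in case (b). If two different geodesics had two common points, the
same would hold for an open set of pairs, contrary to the hypothesis. Nor can a geodesic cross
itself at a point $x$, since a short segment of another geodesic passing close to $x$ would cut the
two branches at different points. So every geodesic is injective or a simple closed curve.

Let $x\in M$. Since $M$ is complete and noncompact, there is a geodesic $\gamma$ with
$\gamma(0)=x$ which is minimizing on $[0,\infty)$. It is not closed, so it is injective. Each
homotopy class of paths from $x$ to $\gamma(1)$ contains a geodesic arc. This arc has two points
in common with $\gamma$, so it coincides with $\gamma|_{[0,1]}$. Hence $M$ is simply connected, and
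therefore diffeomorphic to $\rr^2$.

It remains to exclude a closed geodesic $c$ through $x$. Such a curve bounds a compact disc, and
$\gamma$ crosses it at $x$ and nowhere else. The half $\gamma((0,\infty))$ is unbounded, so the
half $\gamma((-\infty,0))$ lies in the disc. There are then times $t_j\to-\infty$ such that
$\dot\gamma(t_j)$ converges to some vector $v$. Take a short segment of another geodesic through
the base point of $v$, transversal to $v$. For all large $j$ it meets $\gamma$ at a time close to
$t_j$. Since $\gamma$ is injective, this gives infinitely many common points, which is impossible.
Thus all geodesics are injective.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BE}
V.~Bangert and P.~Emmerich.
Area growth and rigidity of surfaces without conjugate points.
\emph{J. Differential Geom.} 94 (2013), 367--385.

\bibitem{BI}
D.~Burago and S.~Ivanov.
Riemannian tori without conjugate points are flat.
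\emph{Geom. Funct. Anal.} 4 (1994), 259--269.

\bibitem{BK}
K.~Burns and G.~Knieper.
Rigidity of surfaces with no conjugate points.
\emph{J. Differential Geom.} 34 (1991), 623--650.

\bibitem{BM}
K.~Burns and V.~S.~Matveev.
Open problems and questions about geodesics.
arXiv:1308.5417.

\bibitem{Busemann}
H.~Busemann.
\emph{The geometry of geodesics}.
Academic Press, New York, 1955.

\bibitem{CG}
J.~Cheeger and D.~Gromoll.
The splitting theorem for manifolds of nonnegative Ricci curvature.
\emph{J. Differential Geom.} 6 (1971), 119--128.

\bibitem{Crofton}
M.~W.~Crofton.
On the theory of local probability, applied to straight lines drawn at random in a plane.
\emph{Philos. Trans. Roy. Soc. London} 158 (1868), 181--199.

\bibitem{Croke}
C.~B.~Croke.
A synthetic characterization of the hemisphere.
\emph{Proc. Amer. Math. Soc.} 136 (2008), 1083--1086.

\bibitem{GGS}
J.~Ge, L.~Guijarro and P.~Sol\'orzano.
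Riemannian rigidity of the parallel postulate in total curvature.
arXiv:1611.07761.

\bibitem{GT}
C.~G\'erard and R.~Tiedra de Aldecoa.
Generalized definition of time delay in scattering theory.
arXiv:math-ph/0609044.

\bibitem{GrG}
L.~W.~Green and R.~Gulliver.
Planes without conjugate points.
\emph{J. Differential Geom.} 22 (1985), 43--47.

\bibitem{GMT}
C.~Guillarmou, M.~Mazzucchelli and L.~Tzou.
Asymptotically Euclidean metrics without conjugate points are flat.
arXiv:1909.01488.

\bibitem{Hopf}
E.~Hopf.
Closed surfaces without conjugate points.
\emph{Proc. Nat. Acad. Sci. U.S.A.} 34 (1948), 47--51.

\bibitem{Santalo}
L.~A.~Santal\'o.
\emph{Integral geometry and geometric probability}.
Addison-Wesley, Reading, Mass., 1976.

\end{thebibliography}

\end{document}
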